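# Seifert fibered surgeries on hyperbolic tunnel number one knots are integral

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that every Seifert fibered surgery on a hyperbolic knot in $S^3$ is integral. We prove this for all knots of tunnel number one. Consequently, the only non-integral exceptional surgeries on such knots are the half-integral toroidal surgeries of Eudave-Muñoz.

## 1. Introduction

The following is one of the main open problems on exceptional Dehn surgery; see [Go].

**Conjecture.** If $K\subset S^3$ is hyperbolic and $K(r)$ is Seifert fibered, where $r=p/q\in\mathbb Q$ and $q\geq 1$, then $q=1$.

It is known when $K(r)$ is a lens space [CGLS], is toroidal [BZ], or contains a Klein bottle [GL2]. This leaves Seifert spaces over $S^2$ with three exceptional fibers. For these, $q\le 8$ by [LM], and $q\ge3$ forces tunnel number at most two [BGL]. The conjecture holds for alternating knots [Ic] and for arborescent knots (completed in [Me]). Issa and McCoy [IM] restrict the manifolds that a counterexample could yield.

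For tunnel number one knots, Li, Moriah and Pinsky proved the Berge conjecture on lens space surgeries [LMP]. For Seifert fibered surgeries, the best previous result we know is Kang's [K2], which builds on [Be] and [K1]. Write the knot exterior as $H[R]$, a genus two handlebody $H$ with a 2-handle attached along a curve $R$. Kang proves integrality *assuming* that the surgery slope is represented by a curve $\alpha\subset\partial H$ disjoint from $R$ with $H[\alpha]$ Seifert fibered. We need no such assumption.

**Theorem A.** *Let $K\subset S^3$ be a hyperbolic knot of tunnel number one and let $r\in\mathbb Q$. If $K(r)$ is Seifert fibered, then $r$ is an integer.*

**Corollary B.** *Let $K\subset S^3$ be hyperbolic, and suppose $K(p/q)$ is not hyperbolic.*

1. *If $q\ge2$ and $K$ has tunnel number one, then $K$ is a Eudave-Muñoz knot and $p/q$ is its half-integral toroidal slope.*
2. *If $q\geq3$, then $K$ has tunnel number exactly two.*

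The new content is the next theorem, which also covers knots in $S^1\times S^2$. We write $\Delta$ for the distance between slopes.

**Theorem C.** *Let $X$ be a compact orientable hyperbolic 3-manifold of Heegaard genus two whose boundary is a torus. Suppose $X(\mu)$ is $S^3$, $S^1\times S^2$, or the connected sum of $S^1\times S^2$ and a lens space. Suppose $Y=X(r)$ is Seifert fibered over $S^2$ with exactly three exceptional fibers, at most one of order two. Then $\Delta(r,\mu)\le1$.*

We do not prove Kang's stronger conjecture [K2, Conjecture 2] that the surgeries in Theorem A all come from primitive/Seifert positions.

**Method.** Berge observed that a wave based at $R$ detects the slope $\mu$ [Be]; we reprove the part we need. We show that a regular fiber of $Y$ lying on the Heegaard surface detects $r$ in a similar way. If $\Delta(r,\mu)\ge2$, the two systems of arcs must form one rigid configuration. That configuration produces a new tunnel, for which it cannot occur. Connections and labels are borrowed from R-R diagrams, as presented in [K1]. A change of tunnel is also used in [LMP].

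## 2. Arcs in a torus with two marked points

Let $\Sigma$ be a closed orientable surface of genus two. A *curve* is an essential simple closed curve. Curves are kept in minimal position, for instance as geodesics. The hyperelliptic involution $\iota$ then preserves every curve and exchanges the two sides of each nonseparating curve [HS].

We write $i(x,y)$ and $x\cdot y$ for geometric and algebraic intersection numbers. Two curves are *coherent* if $i(x,y)=|x\cdot y|$. They *fill* if no curve misses both.

Let $C$ be a nonseparating curve. Cut $\Sigma$ along $C$ and collapse the two boundary circles to points $C^\pm$. This gives a torus $T_C$ with two marked points. A curve $x$ meeting $C$ becomes a family of arcs in $T_C$, its arcs *at $C$*. An arc is an *edge* if it joins $C^+$ to $C^-$, and a *loop* otherwise. Arcs are called disjoint if their interiors are. A *class* of $x$ is a maximal family of parallel arcs, and its *weight* is the number of arcs in it.

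If $x$ and $C$ are coherent and meet, then

$$\text{$x$ has as many classes at $C$ as $C$ has at $x$,}\tag{1}$$

because both numbers equal $i(x,C)$ minus the number of rectangles in $\Sigma-(x\cup C)$.

We say that $x$ **admits** a slope $\lambda$ at $C$ if some simple closed curve of slope $\lambda$ in $T_C$ passes through at most one marked point and is otherwise disjoint from $x$. The same definition applies to families of arcs.

**Lemma 2.1.** *Let $x$ be a curve meeting $C$.*

*(a) The curve $x$ has loops exactly when it is not coherent with $C$. It then has loops at both marked points. They are essential in $T_C$ and have a common slope, and $x$ admits no other slope.*

*(b) Two disjoint nonparallel edges $e,e'$ form an essential curve in $T_C$, whose slope we call $[e,e']$. Every slope admitted by $e\cup e'$ has distance at most one from $[e,e']$.*

*(c) There are at most four pairwise disjoint nonparallel edges. Suppose $x$ is coherent with $C$. If $x$ has at most two classes, then $x$ and $C$ do not fill. If it has at least three, every slope it admits equals $[e,e']$ for two of its edges.*

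*(d) If $e_1,\dots,e_4$ are disjoint edges with $\Delta([e_1,e_3],[e_2,e_4])\ge2$, then they are pairwise nonparallel, and $e_1,e_3$ leave $C^+$ on opposite sides of $e_2\cup e_4$.*

*(e) If $x$ and $C$ fill, any two slopes admitted by $x$ have distance at most one.*

*Proof.* (a) Loops correspond to changes of sign in successive crossings. Counting endpoints gives equally many loops at $C^+$ and $C^-$. An inessential loop at $C^+$ would bound a disk containing $C^-$, leaving no room for a loop at $C^-$. Finally, a closed curve through at most one marked point that otherwise misses $x$ is disjoint from the loops at the other marked point, so it has their slope.

(b) If $e\cup e'$ bounded a disk, the edges would be parallel. A curve as in the definition of "admits" meets $e\cup e'$ at most once.

(c) Two nonparallel edges cut $T_C$ into an annulus. A third must span it, leaving a hexagon. A fourth leaves two quadrilaterals. The corners of these polygons alternate between $C^+$ and $C^-$. So there is no fifth edge, and an essential loop in one of the polygons is a diagonal cutting off one corner.

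(d) Two such cycles sharing an edge have distance at most one, as one sees by contracting that edge. Otherwise they meet only at $C^\pm$, and must cross at both points.

(e) This follows from (a), (b) and (c). ∎

A *meridian* of a handlebody $W$ bounded by $\Sigma$ is a nonseparating curve bounding a disk in $W$. A *system* is a pair of disjoint nonisotopic meridians. Cutting $W$ along the disk of a meridian $C$ gives a solid torus with boundary $T_C$. We call its meridional slope the *$W$-slope* at $C$.

**Lemma 2.2.** *Let $C,E$ be distinct meridians of $W$. In $T_C$, either $E$ is a closed curve of the $W$-slope, or $E$ has loops of that slope. Hence $E$ admits no other slope, and every curve disjoint from $E$ admits the $W$-slope at $C$.*

*Proof.* The case $E\cap C=\emptyset$ is clear. Otherwise an outermost subdisk of the disk bounded by $E$ gives a loop that bounds a disk in the solid torus. Apply Lemma 2.1(a). ∎

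## 3. Waves

From now on $X,\mu,r,Y$ are as in Theorem C. Consider any genus two Heegaard splitting $X=H[R]$, with $\Sigma=\partial H$, and identify $T_R$ with $\partial X$. Filling gives splittings $X(\mu)=H\cup V_\mu$ and $Y=H\cup V$. The curve $R$ is a meridian of both $V_\mu$ and $V$, whose slopes at $R$ are $\mu$ and $r$. Let $K^*\subset V$ be the core of the filling torus.

Since $X$ is irreducible with incompressible boundary, every curve bounding a disk in $H$ meets $R$.

A *wave* of a system $\{Z,Z'\}$ is an essential arc in the four-holed sphere $\Sigma-(Z\cup Z')$ with both ends on one boundary circle. We use the following theorem of Homma–Ochiai–Takahashi [HOT] and Negami–Okita [NO]; see also [LMP, §1.3].

> **Wave theorem.** In a genus two Heegaard diagram of one of the manifolds allowed for $X(\mu)$, either the diagram is standard, or one system has a wave disjoint from the other system.

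In a standard diagram, some separating curve misses all four curves. Call a system of $H$ *reduced* if it has no wave disjoint from $R$. Part (a) of the next lemma is due to Berge [Be].

**Lemma 3.1.** *(a) Reduced systems exist, and each member of one admits $\mu$ at $R$.*

*(b) Let $D$ be a meridian of $H$. If $R$ does not admit the $H$-slope at $D$, then $D$ admits $\mu$ at $R$.*

*Proof.* Let $\{Z,Z'\}$ be a system and $y$ a multicurve such that no curve misses $Z\cup Z'\cup y$. Surgery along a wave at $Z$ disjoint from $y$ gives curves $Z_1,Z_2$ with
$$i(Z_1,y)+i(Z_2,y)\le i(Z,y).$$
One of them, say $Z_1$, is parallel to $Z$ or $Z'$. It is not parallel to $Z$, since $Z_2$ would then miss $Z\cup Z'\cup y$. So the wave is a loop in $T_Z$ with the slope of $Z'$. Moreover, $\{Z_2,Z'\}$ is a system with fewer intersections with $y$.

With $y=R$, this shows that a system of $H$ meeting $R$ minimally is reduced.

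Given a reduced system $\{D,D'\}$, choose a system $\{R,M\}$ of $V_\mu$ with $M$ meeting $D\cup D'$ minimally. This diagram is not standard, so it has a wave. The wave cannot be at $D$, $D'$ or $M$. Hence it is at $R$ and has slope $\mu$. This proves (a).

For (b), complete $D$ to a system $\{D,D'\}$ with $i(D',R)$ minimal. A wave disjoint from $R$ cannot be at $D'$ by minimality, or at $D$ by hypothesis. Apply (a). ∎

## 4. Frames

Let $\{W,W'\}=\{H,V\}$. A **$W$-frame** is a pair $(s,C)$, where $s$ is a separating curve bounding a disk in $W$, and $C$ is a meridian of $W'$ with $i(s,C)=2$.

The curve $s$ cuts $\Sigma$ into once-punctured tori $\Sigma_1,\Sigma_2$, the *sides*. Its disk cuts $W$ into solid tori $U_1,U_2$. Let $m_i\subset\Sigma_i$ be the meridian of $U_i$, and let $f_i\subset\Sigma_i$ be the nonseparating curve disjoint from $C$. The *meridians of the frame* are $C$ and the two *side meridians* $m_1,m_2$. When discussing a frame, we always take $\{i,j\}=\{1,2\}$.

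The curves $C,f_1,f_2$ cut $\Sigma$ into two pairs of pants, each bounded by one copy of each curve. In particular $f_1,f_2$ have a common slope $\varphi$ in $T_C$. Put $a_i=i(m_i,f_i)$, and let $a_0$ be the distance from $\varphi$ to the $W'$-slope.

The manifold $W[C]$ consists of $U_1$ and $U_2$ joined by a thickened annulus from $f_1$ to $f_2$. Its complement in $Y$ is the solid torus $U_0$ obtained by cutting $W'$ along $C$. If some $a_k\le1$, then $Y$ would be reducible or have Heegaard genus at most one. So the cores of $U_0,U_1,U_2$ are the exceptional fibers of $Y$, of orders $a_0,a_1,a_2$, and $f_1,f_2$ are regular fibers. Thus:

**(F1)** Each $a_k\ge2$, and at most one equals $2$.

**(F2)** Cutting the appropriate handlebody along any meridian of the frame leaves a neighborhood of an exceptional fiber. Its exterior in $Y$ is Seifert fibered over the disk with two exceptional fibers.

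**(F3)** The curves $C$ and $m_i$ are coherent and meet $a_i$ times. Each has exactly two classes at the other, and these form a cycle with the slope of $f_j$.

To see (F3), cap off $\Sigma_i$ and close up the arc $C\cap\Sigma_i$. Together with $m_i$, it cuts the torus into $a_i$ squares, and the puncture lies between two distinct squares. So $C\cup m_i$ has exactly $a_i-2$ rectangular regions, all in $\Sigma_i$. The remaining region contains $f_j$.

A frame has two **triples** $(D,f,E)$. Here $f=f_i$ and $\{D,E\}=\{C,m_j\}$, named so that $D$ is the meridian of $H$ and $E$ is the meridian of $V$. The curve $f$ misses $D\cup E$.

**(F4)** The curve $f$ is a proper power in both $\pi_1H$ and $\pi_1V$. Its two maximal roots, based on $f$, generate the nonabelian group $\pi_1Y$.

Indeed, the roots are the cores of $U_0$ and $U_i$. These solid tori meet in an annulus around $f$, and their union is the exterior of the third exceptional fiber.

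**Lemma 4.1.** *Let $Z$ be a meridian of one of $H,V$. Suppose that attaching a 2-handle along $Z$ to the other gives a Seifert space $N$ over the disk with two exceptional fibers. Then $Z$ is a meridian of a frame.*

*Proof.* By Boileau–Rost–Zieschang [BRZ], every genus two splitting of $N$ has one of two forms. Either the handlebody is a neighborhood of the two exceptional fibers and an arc $\tau$ joining them, or the compression body is a neighborhood of $\partial N$, one exceptional fiber, and an arc $\tau$ joining these. In both cases $\tau$ projects to an embedded arc in the base.

The fibration extends over $Y$. So one of $H,V$ is a neighborhood of two fibers joined by $\tau$. Let $s$ encircle $\tau$. The vertical annulus containing $\tau$, cut along $\tau$, is a disk in the other handlebody whose boundary $C$ crosses $s$ twice. In the first case $Z=C$. In the second, $Z$ is a side meridian. ∎

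Call the side $\Sigma_i$ *flippable* if one of the two classes of $m_i$ at $C$ has weight one.

**Lemma 4.2.** *Suppose one class of $m_i$ at $C$ has weight one, and let $e$ be an edge of the other class. Put $s'=\partial N(C\cup e)$. Then $(s',m_i)$ is a $W'$-frame. Its side meridians are $C$ and the closed curve of the $W'$-slope in $T_C$ disjoint from $e$.*

*Proof.* The once-punctured torus $N(C\cup e)$ contains the meridian $C$, so $s'$ bounds a disk in $W'$. Exactly one arc of $m_i-C$ cannot be pushed into $N(C\cup e)$, so $i(s',m_i)=2$. ∎

We call this operation a *flip*.

A *connection* of $R$ is an arc of $R\cap\Sigma_i$. Its *label* is the number of times it crosses $m_i$; these crossings all have the same sign. A connection of label $0$ separates the two copies of $m_i$ in $\Sigma_i-m_i$. It therefore meets every arc in $\Sigma_i$ running from one side of $m_i$ to the other.

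Note that $R$ is never a meridian of a frame, by (F2) and the hyperbolicity of $X$.

**Lemma 4.3.** *If a side $\Sigma_i$ of an $H$-frame $(s,E)$ is not flippable, then $R$ has a connection of label at least two in $\Sigma_i$.*

*Proof.* The two arcs of $s$ are loops of slope $\varphi$ cutting $T_E$ into the annuli $\Sigma_1-E$ and $\Sigma_2-E$. By Lemma 2.2, $R$ contains a loop or closed curve in $T_E$ whose slope has distance $a_0\ge2$ from $\varphi$. So some connection of $R$ misses $E$ and crosses $\Sigma_i-E$ from one arc of $s$ to the other. It crosses all the arcs of one of the two classes of $m_i$, and both classes have weight at least two. ∎

**Lemma 4.4.** *Let $(D,f,E)$ be a triple.*

*(a) The curves $D$ and $R$ fill.*

*(b) At $R$, either $f$ has loops of slope $r$, or $f$ is coherent with $R$ and has edges $e,e'$ with $[e,e']=r$.*

*Proof.* (a) Suppose not. Since $D\cup R$ is connected, some nonseparating curve $g$ misses it. Let $F$ be the core of $H$ cut along $D$, an exceptional fiber of $Y$. Then $g$ lies on $\partial N(F)$ and is parallel in $X$ to an essential simple curve on $\partial X$. Such a curve is neither trivial nor a proper power in $\pi_1X$. So $g$ is a longitude of $F$, and $F$ is isotopic to a curve on $\partial X$.

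The slope of this curve is not $r$, since $F$ is not a trivial knot. Pushing it into the filling torus embeds $X$ in $Y-F$ with incompressible boundary. Every $\mathbb Z^2$ in $\pi_1(Y-F)$ meets the center nontrivially. So $\pi_1X$ has nontrivial center, a contradiction.

(b) By (a), $f$ meets $R$. By Lemma 2.2, it admits $r$. Lemma 2.1 gives the conclusion if $f$ has loops or at least three classes.

Suppose $f$ has a single class of edges $e$. Then $f$ lies in the once-punctured torus $N(R\cup e)$. Its boundary bounds a disk cutting off from $V$ a solid torus contained in $X$. So both roots in (F4) come from elements of $\pi_1X$ having $f$ as a power. They commute, since $\pi_1X$ is torsion-free and centralizers of its nontrivial elements are abelian. This contradicts (F4).

Suppose $f$ has two classes of edges $e,e'$ with $[e,e']\neq r$. By Lemma 2.1(b), $\Delta([e,e'],r)=1$. Choose disjoint closed curves $P,Q\subset T_R$ of slope $r$, each crossing $e\cup e'$ once, in $e$ and $e'$ respectively. They form a system of $V$. In the dual basis, $f$ is a positive word recording the order in which it traverses the two classes.

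Number the points of $f\cap R$ along $R$ by $\mathbb Z/n$. With only two classes, the first return map of $f$ preserves cyclic order, so it is a rotation. It is transitive because $f$ is connected. The starting points of the edges parallel to $e$ form a nonempty proper interval. No nontrivial rotation preserves such an interval, so the word is not a proper power. This again contradicts (F4). ∎

## 5. Choosing a frame

**Proposition 5.1.** *If the splitting $H\cup V$ has a frame, then it has one of the following two kinds.*

*(I) A $V$-frame $(s,D)$ such that $D$ admits $\mu$ at $R$.*

*(II) An $H$-frame $(s,E)$ such that $R$ has a connection of label at least two on each side, and both side meridians admit $\mu$ at $R$.*

*If a meridian $E_0$ of $V$ belongs to the given frame and misses $R$, the new frame can be chosen to contain $E_0$.*

*Proof.* Consider first an $H$-frame with no flippable side. By Lemma 4.3, $R$ has a connection of label at least two on each side, and hence none of label $0$. In $\Sigma-(m_1\cup m_2)$, it therefore has arcs joining $m_1^+$ to $m_1^-$, joining $m_2^+$ to $m_2^-$, and joining a copy of $m_1$ to a copy of $m_2$. Applying $\iota$ gives an arc joining the other two copies. These four arcs form a cycle through the four holes, so no wave misses $R$. By Lemma 3.1, the frame is of kind (II).

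An $H$-frame with a flippable side flips to a $V$-frame containing its meridian of $V$. So we may assume that a $V$-frame exists. Choose one, $(s,D)$, with $i(D,R)$ minimal. If $E_0$ is given, minimize only over frames containing $E_0$.

By Lemma 3.1(b), it suffices to show that $R$ does not admit the $H$-slope at $D$. Suppose it does. Since $D$ and $R$ fill, there is a loop $\sigma\subset T_D$ of the $H$-slope disjoint from $R$.

Remove all bigons of $\sigma$ with $s,m_1,m_2$, and all half-bigons, whose third side is on $D$. This can be done keeping $\sigma$ disjoint from $R$. Indeed, $R$ cannot enter a bigon, and its arcs in a half-bigon can be pushed out by triangle moves, which change no intersection number.

*Step 1: $\sigma$ crosses each $m_i$, always with the same sign.*

It crosses $m_i$ by (F3) and Lemma 2.1(b), since $a_0\geq2$. Two successive crossings of opposite sign would give a loop at $m_i$ disjoint from $D$ and $R$. This loop is essential in $T_{m_i}$, since otherwise it would enclose the other marked point and $D$ would have only one class. By (F3) and Lemma 2.1(b), its slope has distance at most one from that of $f_j$. By Lemma 2.2 applied to $R$, it has the $V$-slope. But these slopes have distance $a_j\ge2$.

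Call $\Sigma_i$ *blocked* if $\sigma$ has a subarc in $\Sigma_i$ running from one side of $m_i$ to the other.

*Step 2: we may assume that on an unblocked side $\Sigma_i$, the loop $\sigma$ crosses only one class of $m_i$, and that this class has weight one.*

When $\sigma$ crosses a class, it crosses all its arcs in succession, passing through rectangles in $\Sigma_i$. So on an unblocked side it crosses only classes of weight one. If $a_i\ge3$, there is at most one such class.

Suppose $a_i=2$ and $\sigma$ crosses both edges of $m_i$. Take a subarc $\tau$ of $\sigma$ from one edge to the other with interior disjoint from $m_i$. Orient $m_i$ so that both edges run from $D^+$ to $D^-$. By Step 1, the two crossings pass through the cycle formed by these edges in opposite directions. So $\tau$ has both ends on one boundary circle of the annulus $\Sigma-(D\cup m_i)$, and is parallel to an arc $d$ of $D-m_i$.

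Replace $s$ by $\partial N(m_i\cup d)$ and remove its bigons with $\sigma$. We get a $V$-frame with the same $D$ and $m_i$ in which $\Sigma_i$ is blocked. Its other side has $a_j\ge3$ by (F1). This completes Step 2. If $E_0$ is given, we need Step 2 only for the side containing $E_0$. We make the replacement only for that side, so $E_0$ is retained.

*Step 3: a frame with smaller $i(D,R)$.*

The meridian $R$ of $V$ differs from $m_1,m_2$, so it meets $s$. An outermost subdisk of its disk gives a connection of label $0$ on some side $\Sigma_i$. If $E_0$ is given, take the side containing $E_0$, where all labels are $0$. Since $\sigma$ misses $R$, this side is unblocked.

Let $e$ be an edge of the class of $m_i$ missed by $\sigma$. Surgery on $D$ along $\sigma$ gives meridians $D_1,D_2$ of $H$, parallel in $T_D$ to $\sigma$ on its two sides. One of them, say $D_1$, misses $e$. Since $D_2$ meets $R$,
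$$i(D_1,R)\le i(D,R)-i(D_2,R)<i(D,R).$$

Flip using $e$. This gives an $H$-frame $(s',m_i)$ with side meridians $D$ and $D_1$. An arc of $R-D$ misses $\sigma$, so it cannot cross $D_1$ twice with the same sign. Hence $R$ has no connection of label at least two on the side containing $D_1$. By Lemma 4.3, that side is flippable. Flipping it gives a $V$-frame $(s'',D_1)$ with $m_i$ as a side meridian, contradicting minimality. ∎

## 6. Consequences of distance at least two

In Sections 6–8 we assume, for a contradiction, that $\Delta(r,\mu)\ge2$. The results of this section hold for *every* genus two splitting of $X$.

**Lemma 6.1.** *Let $(D,f,E)$ be a triple such that $D$ admits $\mu$ at $R$.*

*(a) Both $D$ and $f$ are coherent with $R$. At $R$, the curve $D$ has exactly three classes $e_1,e_2,e_3$, which can be numbered so that $[e_1,e_3]=\mu$.*

*(b) The curve $E$ meets $R$.*

*Proof.* Since $D$ and $R$ fill, $D$ does not admit $r$, by Lemma 2.1(e). So $f$ has no loop of slope $r$. By Lemma 4.4(b), $f$ is coherent with $R$ and has edges $e_2,e_4$ with $[e_2,e_4]=r$. By Lemma 2.1(b), $f$ does not admit $\mu$.

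A loop of $D$ would have slope $\mu$ and miss $f$, so $D$ has no loops. By Lemma 2.1(c), $D$ has at least three classes, including $e_1,e_3$ with $[e_1,e_3]=\mu$. By Lemma 2.1(c) and (d), the edges $e_1,\dots,e_4$ are pairwise nonparallel and represent all classes of $D\cup f$. Since $D$ admits $\mu$, it does not contain both $e_2$ and $e_4$. This proves (a), after exchanging $e_2$ and $e_4$ if necessary.

Suppose $E$ misses $R$. It also misses $f$, so it is the core of the annulus $T_R-(e_2\cup e_4)$. Orient $D$ so that its edges run from $R^+$ to $R^-$. By Lemma 2.1(d), $e_1$ and $e_3$ span this annulus in opposite directions. So $D$ and $E$ are not coherent, contradicting (F3). ∎

**Corollary 6.2.** *Every meridian of $V$ that belongs to a frame meets $R$.*

*Proof.* If such a meridian $E_0$ misses $R$, Proposition 5.1 places it in a triple $(D,f,E_0)$ with $D$ admitting $\mu$. This contradicts Lemma 6.1(b). ∎

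Corollary 6.2 treats the situation studied in [K2]. The next lemma reduces other situations to it by changing the tunnel.

**Lemma 6.3.** *Let $D$ be a meridian of $H$ belonging to a frame. No curve meets one of $D,R$ exactly once and misses the other.*

*Proof.* Suppose $g$ is such a curve, and let $Z\in\{D,R\}$ be the one it misses. Since $D$ and $R$ fill, $i(D,R)>1$, so $g$ is not isotopic to $Z$. Two disjoint nonisotopic nonseparating curves in genus two have connected complement. Thus $Z$ is nonseparating in $\Sigma-g$.

Let $F$ be the core of $H$ cut along $D$. The exterior of $F\cup K^*$ in $Y$ is $\Sigma\times[0,1]$ with 2-handles attached along $D\times0$ and $R\times1$. Drill out the arc $t=\{z\}\times[0,1]$, where $z\in g-(D\cup R)$.

The annulus $g\times[0,1]$ becomes a disk that meets one attaching curve once and misses the other. Canceling that 2-handle leaves the genus three handlebody $(\Sigma-N(g))\times[0,1]$ with a 2-handle along $Z$. Some proper arc in $\Sigma-N(g)$ meets $Z$ once, so this handle cancels too. What remains is a genus two handlebody $H^*$.

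Thus $Y=H^*\cup N(F\cup t\cup K^*)$ is induced by another genus two splitting $X=H^*[R^*]$, where $R^*$ is a meridian of $F$. Let $E^*$ be a meridian of $K^*$. It misses $R^*$, and $H^*[E^*]$ is the exterior of $F$ in $Y$. By (F2) and Lemma 4.1, $E^*$ belongs to a frame of the new splitting. This contradicts Corollary 6.2. ∎

## 7. There is no frame

**Proposition 7.1.** *The splitting $H\cup V$ has no frame.*

*Proof.* We exclude the two kinds in Proposition 5.1.

### Kind (I)

Let $e_1,e_2,e_3$ be the classes of $D$ given by Lemma 6.1. By Corollary 6.2 and Lemma 2.2, both $m_1$ and $m_2$ have loops of slope $r$ at $R^+$ and at $R^-$. Their loops at $R^+$ are disjoint and lie in the annulus complementary to a loop at $R^-$, so they are parallel.

Since $f_i$ misses $m_j$, one loop of slope $r$ is therefore disjoint, up to isotopy, from all edges of $f_1\cup f_2$. As $[e_1,e_3]=\mu$, Lemma 2.1(b) shows that these edges do not include both $e_1$ and $e_3$. Say they do not include $e_1$.

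Suppose the class $e_1$ of $D$ has weight at least two. The rectangle between two adjacent arcs of this class misses $f_1\cup f_2$. One of its other sides is an arc of $R-D$, which joins $D^+$ to $D^-$ by coherence. This is impossible, since $f_1\cup f_2$ separates $D^+$ from $D^-$.

So $e_1$ has weight one. The core of the annulus $T_R-(e_2\cup e_3)$ then misses $R$ and meets $D$ once, contradicting Lemma 6.3.

### Kind (II)

Apply Lemma 6.1 to both triples. Then $R$ is coherent with $m_1,m_2,f_1,f_2$, and $R$ meets $E$. By (1), $R$ has exactly three classes at each $m_j$.

*Step 1: $R$ has exactly two classes of connections on each side.*

There are no connections of label $0$. So an arc of $R-m_j$ either lies in $\Sigma_j$ or contains exactly one connection in $\Sigma_i$. Arcs of the first type exist. An arc parallel to one of the second type contains a parallel connection. Hence there are at most two classes of connections in $\Sigma_i$. If there were only one, a curve in $\Sigma_i$ would miss $R\cup m_j$, contradicting Lemma 4.4(a).

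Orient $R$. By coherence with $m_i$, parallel connections are oriented alike. The two classes thus give a basis $\gamma_i,\gamma_i'$ of $H_1(\Sigma_i,s)$. Let $n_i,n_i'$ be their weights. Orient $f_i$ so that $R$ crosses it positively, and name the classes so that
$$0\le u_i:=\gamma_i\cdot f_i\le u_i':=\gamma_i'\cdot f_i.$$
The numbers $u_i,u_i'$ are coprime. Put $k_i=u_i'-u_i$.

It suffices to show that one of the four weights equals one. For then the closed curve in that $\Sigma_i$ parallel to the other class meets $R$ once and misses $m_j$, contradicting Lemma 6.3.

*Step 2: a curve disjoint from $R$.*

Around $s$, in a suitable direction, the endpoints of the connections in $\Sigma_i$ form four blocks:
$$\text{starts of }\gamma_i,\quad\text{starts of }\gamma_i',\quad\text{ends of }\gamma_i,\quad\text{ends of }\gamma_i'.\tag{2}$$
Starts on one side are ends on the other. So the same two points $z,z'\in s-R$ separate starts from ends on both sides. In $\Sigma_i-R$ they are joined by an arc of class $\pm(\gamma_i'-\gamma_i)$. The two arcs form a nonseparating curve $\alpha\neq R$ with
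$$\alpha\cap R=\emptyset,\qquad i(\alpha,s)=2,\qquad|\alpha\cdot f_i|=k_i.$$

The slope of $\alpha$ in $T_R$ is not $r$, since otherwise $(s,\alpha)$ would be a frame violating Corollary 6.2. So $\alpha$ is a nonzero multiple of $K^*$ in $H_1(V)$.

Let $\hat E,\hat R\subset V$ be disks bounded by $E,R$. Since $E$ is homologous in $\Sigma$ to $\pm f_1\pm f_2$,
$$|K^*\cdot\hat E|\le|\alpha\cdot E|\le k_1+k_2.\tag{3}$$

*Step 3: counting subdisks.*

Write $i(R,E)=2\ell$, with $\ell\ge1$. We may assume that $\hat E$ cuts $\hat R$ into $\ell+1$ disks. They lie in the solid torus $U_0$, whose core we call $F_0$.

Every arc of $R-E$ meets $f_1\cup f_2$. Otherwise it would be a loop of slope $\varphi$, contrary to Lemma 2.2. So the boundary of each subdisk meets $f_1\cup f_2$, and only positively. Each subdisk is therefore a meridian disk of $U_0$, and all are oriented alike. Hence
$$|F_0\cdot\hat R|=\ell+1,\qquad i(R,f_1)=i(R,f_2)=a_0(\ell+1).\tag{4}$$

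The disks $\hat R,\hat E$ define primitive functionals on $H_1(V)=\mathbb Z^2$, with kernels generated by $K^*$ and $F_0$ respectively. So $|F_0\cdot\hat R|$ and $|K^*\cdot\hat E|$ both equal $|\det(F_0,K^*)|$. By (3),
$$\ell+1\le k_1+k_2.\tag{5}$$

Cut $R$ along $f_1\cup f_2$. By (4), the number of arcs with both ends on $f_1$ equals the number with both ends on $f_2$. Each such arc joins opposite sides of its $f_i$, and so crosses $E$. Thus each of the two numbers is at most $\ell$. Counting those arcs that lie inside connections gives
$$n_i'(u_i'-1)\le\ell.\tag{6}$$

*Step 4: some weight is one.*

Number the sides so that $k_1\ge k_2$. By (5), $k_1\geq1$. If $u_1\ge1$, then (5) and (6) give $n_1'k_1\le\ell\le2k_1-1$, so $n_1'=1$.

If $u_1=0$, then $u_1'=k_1=1$, and (5) gives $k_2=\ell=1$. If moreover $u_2\ge1$, then (6) gives $n_2'=1$.

It remains to treat $u_1=u_2=0$ and $u_1'=u_2'=\ell=1$. By (4), $n_1'=n_2'=2a_0=:n'$. The two sides have equally many connections, so $n_1=n_2=:n$.

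The curves $f_1,f_2$ cut $R$ into $2n'$ arcs, at most two of which meet $E$. Each of the others runs from $f_1$ to $f_2$ within a pair of pants and crosses $s$ once. So a $\gamma_1'$-connection meets a $\gamma_2'$-connection at no fewer than $2n'-2>0$ points of $s$.

Now use (2), with a fixed orientation of $s$. For a given side, the unprimed block comes first on both arcs of $s-\{z,z'\}$, or last on both. If the two sides had the same pattern, the unprimed connections would close up by themselves, and $R$ would be disconnected. So the patterns are opposite, and the primed blocks overlap in $\max(0,n'-n)$ points on each arc. Therefore $2(n'-n)\ge2n'-2$, and $n=1$. ∎

## 8. Proof of Theorem C

The splitting $H\cup V$ is irreducible, because $Y$ is irreducible and has Heegaard genus two. By Moriah–Schultens [MS], every irreducible splitting of an orientable Seifert space with orientable base is vertical or horizontal.

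In a vertical splitting, an exceptional fiber is a core of one of the handlebodies. Lemma 4.1 then gives a frame, contrary to Proposition 7.1.

So the splitting is horizontal. In genus two this means that $\Sigma$ is the union of two pages of an open book, whose binding $s$ is a fiber and whose page $S$ is a once-punctured torus. The monodromy is freely isotopic to a periodic map. The quotient of $S$ by this map is the base orbifold minus a disk. The period is therefore $3$, $4$ or $6$, since the base is a sphere with at most one point of order two.

Take $S$ to be a flat square or hexagonal torus with the origin blown up to its circle of directions $\mathbb R/2\pi\mathbb Z$. Write
$$V=S\times[0,1],\qquad \Sigma=S_0\cup(\partial S\times[0,1])\cup S_1,$$
with $s$ the core of the annulus. The meridians of $H$ are the images of those of $V$ under a homeomorphism $\Phi$ of $\Sigma$. It is the identity on $S_0$, a rotation by a real angle $\vartheta$ on $S_1$, and $(\theta,t)\mapsto(\theta+t\vartheta,t)$ on the annulus. Here $\vartheta\notin\pi\mathbb Z$, and after a reflection $\vartheta>0$.

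### The case $\vartheta<2\pi$

Let $a$ be a shortest straight arc in $S$, leaving the origin in direction $0$. Let $a'$ be its rotation by $\vartheta$. These arcs correspond to a basis of the lattice. Let $x,y$ be the generators of $\pi_1V$ dual to $a\times[0,1]$ and $a'\times[0,1]$.

The meridian $D=\Phi(\partial(a\times[0,1]))$ of $H$ has four pieces. It runs along $a\times0$, crosses the annulus from angle $0$ to $\vartheta$, runs along $a'\times1$, and returns from angle $\vartheta+\pi$ to $\pi$.

If $\vartheta<\pi$, these pieces read $x,\ 1,\ y,\ 1$. Then $V[D]$ is a solid torus and $Y$ has genus at most one, a contradiction.

If $\pi<\vartheta<2\pi$, they read $x,\ y^{-1}x^{-1},\ y,\ x^{-1}y^{-1}$. With $w=y^{-1}$, this gives
$$\pi_1V[D]=\langle x,w\mid wxw=xwx\rangle .$$
So $V[D]$ is irreducible and has the trefoil group. By Waldhausen's theorem on Haken manifolds with center [Wa], it is Seifert fibered, necessarily over the disk with two exceptional fibers. Lemma 4.1 gives a frame, contrary to Proposition 7.1.

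### The case $\vartheta>2\pi$

Fix a lift $\tilde s$ of $s$ to the universal cover of $\Sigma$. A lift of a curve crossing $\tilde s$ begins, on each side, with a lift of an essential arc of $S_0$ or $S_1$. Straightening these arcs gives lifted directions $(\theta_0,\theta_1)\in\mathbb R^2$. If two lifts have different values of $\theta_k$, their ideal endpoints on that side occur in the corresponding order.

Call $\theta_1-\theta_0$ the *twist* of the crossing. The map $\Phi$ adds $\vartheta$ to each twist, and a lift of $\iota$ adds $\pi$ to both coordinates.

*Every meridian of $V$ has a crossing of twist $\le0$ and one of twist $\ge0$.* It crosses $s$, since the pages are incompressible. Project it to $S$, and give the interior of $S$ a cusped hyperbolic metric. Its arcs lift to a chain of geodesics, each sharing an ideal endpoint with the next. The chain closes up because the curve is null-homotopic in $V$.

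Crossings of $s$ go alternately from $S_0$ to $S_1$ and back. If all twists had the same strict sign, the chain would therefore turn alternately left and right. Each geodesic would separate its predecessor from its successor, and the chain could not close up. This proves the claim.

*The curve $s$ has a loop of slope $\mu$ at $R$.* Let $D$ belong to a reduced system of $H$. It has a lift $\tilde D$ with coordinates $(\psi_0,\psi_1)$ such that $\psi_1-\psi_0\ge\vartheta$. The curve $R$ has lifts $\tilde R_k$, for $k\in\mathbb Z$, with coordinates $(\theta_0+k\pi,\theta_1+k\pi)$ such that $\theta_1\le\theta_0$.

The lift $\tilde D$ crosses $\tilde R_k$ whenever
$$\psi_0-\theta_0<k\pi<\psi_1-\theta_1.$$
This interval is longer than $2\pi$. So $\tilde D$ crosses some $\tilde R_k$ and $\tilde R_{k+1}$. Between them, $\tilde D$ and $\tilde s$ cross the same lifts of $R$ in the same order. Hence every arc of $s-R$, or its image under $\iota$, is parallel to an arc of $D-R$.

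Since $s$ is separating, it has loops at $R$. One of them, $\sigma$, is thus parallel to a loop of $D$. By Lemmas 3.1(a) and 2.1(a), $\sigma$ has slope $\mu$.

*Conclusion.* Straighten the arcs of $R\cap S_0$. The arc $\sigma$ joins two consecutive endpoints of these arcs.

Suppose the arcs are all parallel and $\sigma$ lies on their complementary annulus in $S_0$. The core $c$ of that annulus misses $R$ and has slope $\mu$. It represents $\pm\Delta(r,\mu)K^*$ in $H_1(V)$. But $c$ is primitive in $H_1(V)=H_1(S)$, a contradiction.

Otherwise some nonseparating curve $c\subset S_0$ has an arc at $R$ parallel to $\sigma$. If $\sigma$ lies between two adjacent parallel arcs, take any $c$ crossing them. If it lies between consecutive directions given by a lattice basis $v,v'$, take the straight closed curve of direction $v-v'$.

This curve $c$ has a loop of slope $\mu$, so it admits only $\mu$. It also misses the meridian $\partial(b\times[0,1])$ of $V$, where $b\subset S$ is the essential arc disjoint from $c$. That meridian is not $R$, because $c$ meets $R$. By Lemma 2.2, $c$ admits $r$. So $r=\mu$, a contradiction. This proves Theorem C. ∎

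## 9. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Suppose $K(r)$ is Seifert fibered and $r\notin\mathbb Z$. Its first homology is finite, so the base is $S^2$ or $\mathbb{RP}^2$. A non-integral surgery on a hyperbolic knot has noncyclic fundamental group [CGLS], contains no Klein bottle [GL2], and is not a toroidal Seifert space [BZ]. Hence the base is $S^2$, there are exactly three exceptional fibers, and their orders are not $(2,2,n)$. The exterior of $K$ has Heegaard genus two. Theorem C now gives a contradiction. ∎

*Proof of Corollary B.* By geometrization, $K(p/q)$ is reducible, toroidal or Seifert fibered. Reducible surgeries are integral [GL1]. Non-integral toroidal surgeries on hyperbolic knots are exactly the half-integral ones of Eudave-Muñoz [GL3]. With Theorem A, this proves (1).

If $q\ge3$, the same results and those quoted in the preceding proof show that $K(p/q)$ is Seifert fibered over $S^2$ with three exceptional fibers. It has finite first homology, so it is non-Haken, and its Heegaard genus is two. By [BGL, Corollary 1.4], a hyperbolic knot with such a surgery and $q\geq 3$ has tunnel number at most two. Theorem A excludes tunnel number one. ∎
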